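\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newproof{proof}{Proof}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\polylog}{\operatorname{polylog}}

\begin{document}
\begin{frontmatter}
\title{A Near-Linear Bound for the $k$-Level of Polynomials and its Kinetic Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $k$-level of $n$ polynomials of bounded degree, totally or partially defined, has complexity $O(n^{1+\eps})$ for every $k$ and every $\eps>0$. This is optimal up to the factor $n^\eps$. The best previous bound for arbitrary bounded degree was $O(n^{5/3}\polylog n)$.

As an application, we show that the $k$-nearest neighbor graph and the $k$-Semi-Yao graph of $n$ points on polynomial trajectories in $\mathbb{R}^d$ change $O(n^{2+\eps})$ times, for any $k$.

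As another application, we obtain kinetic data structures that track a median with $O(n^{1+\eps})$ events, and all the $k$-nearest neighbor sets with $O(n^{2+\eps})$ events.
\end{abstract}
\end{frontmatter}

\section{Introduction}
Many questions about moving objects ask for the object of a given rank: the median position, the $k^{th}$ nearest neighbor, or the $k^{th}$ point in a cone. Any structure that tracks such an object must act whenever the answer changes. When the trajectories are polynomials, the number of these changes is the complexity of a level in an arrangement of polynomials. In this paper we determine its exponent.

\subsection{Problem Statement}
Consider $n$ polynomials of degree at most $s$, each restricted to an interval, with no two graphs overlapping. Their \textit{$k$-level} follows the $k^{th}$ lowest of those defined at time $t$. Its \textit{complexity} is the number of maximal time intervals on which it follows a single polynomial. Let $\phi(n)$ be the largest possible complexity over all $k$, with $s$ fixed.

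The \textit{$k$-nearest neighbor graph} ($k$-NNG) of a point set joins each point to its $k$ nearest neighbors. The \textit{$k$-Semi-Yao graph} ($k$-SYG) of Rahmati, Abam, King, and Whitesides~\cite{RAKW} divides the space around each point into $O(1)$ cones, and joins the point to the $k$ points of each cone that come first along its axis. A \textit{reverse $k$-nearest neighbor} query asks which points would have the query point among their $k$ nearest neighbors.

\subsection{KDS Framework}
A \textit{kinetic data structure} (KDS)~\cite{BGH} keeps a set of certificates which together prove that the current answer is right. An \textit{event} is the failure of a certificate. A KDS is \textit{responsive} if it handles each event in polylogarithmic time, \textit{compact} if it has $O(n\polylog n)$ certificates, and \textit{local} if each point is in $O(\polylog n)$ of them. Throughout, the coordinates of the points are polynomials of bounded degree in general position, and the dimension is fixed.

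\subsection{Related Work}
\paragraph{Stationary setting.}
For lines, the $k$-level problem is the $k$-set problem of Lov\'asz and of Erd\H{o}s, Lov\'asz, Simmons, and Straus~\cite{Lov,ELSS}. Dey~\cite{Dey} proved the bound $O(n^{4/3})$. A recent preprint of OpenAI~\cite{OAI} lowers the exponent by an unspecified constant, for complete straight lines only. T\'oth~\cite{Toth} gave the lower bound $n2^{\Omega(\sqrt{\log n})}$.

For higher degrees, one approach cuts the curves into pseudo-segments~\cite{TT,Chan1}, and another uses an inequality of Chan~\cite{Chan2,Chan3}. They give $O(n^{3/2}\log n)$ for parabolas~\cite{Chan2,MT}; see~\cite{Cut} for recent work on cutting them. For any bounded degree, Sharir and Zahl~\cite{SZ} proved $O(n^{5/3}\polylog n)$.

\paragraph{Kinetic setting.}
Agarwal, Kaplan, and Sharir~\cite{AKS} maintain all the $1$-nearest neighbors with a near-quadratic number of events. For general $k$, Rahmati \emph{et al.}~\cite{RAKW} show that the $k$-SYG changes $O(n\phi(n))$ times. Their KDS for all the $k$-nearest neighbors, which also answers reverse queries, processes $O(n^2\phi(n))$ events, and they ask for fewer.

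\subsection{Our Contributions}
\begin{theorem}\label{main}
For every fixed degree $s$ and every $\eps>0$, $\phi(n)=O(n^{1+\eps})$.
\end{theorem}
Table~\ref{tab} lists the consequences, all of which hold for every $k$. Our KDS keeps the set of $k$ nearest neighbors of each point and the $k^{th}$ one. Unlike the KDS of~\cite{RAKW}, it does not keep the set sorted.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|}\hline
\textsl{Quantity} & \textsl{Previous} & \textsl{Here}\\\hline
$k$-level of polynomials & $O(n^{5/3}\polylog n)$~\cite{SZ} & $O(n^{1+\eps})$\\\hline
Changes to the $k$-NNG & $O(n^{8/3}\polylog n)$, from~\cite{SZ} & $O(n^{2+\eps})$\\\hline
Changes to the $k$-SYG & $O(n\phi(n))$~\cite{RAKW} & $O(n^{2+\eps})$\\\hline
Changes to the median distance & $O(n^{10/3}\polylog n)$~\cite{SZ} & $O(n^{2+\eps})$\\\hline
Events for reverse $k$-NN queries & $O(n^2\phi(n))$~\cite{RAKW} & $O(n^{2+\eps})$\\\hline
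\end{tabular}
\caption{Earlier and new bounds.}\label{tab}
\end{table}

The proof supposes that the true exponent exceeds $1$. It studies an extremal example, in which few polynomials meet the level in many places. These polynomials cannot be nearly parallel, so many of them meet one another near a typical point of the level. This gives two moves: change the polynomial and keep the time, or change the time and keep the polynomial. At most scales, both moves nearly preserve the uniform distribution. Their commutator is a vertical displacement, so the polynomials are evenly spread over long ranges of vertical scales. In such a range the example is wasteful, which is a contradiction.

When $s\ge2$, the polynomials can have contact of any order $j\le s$. We therefore induct on this order, and carry out the two moves in a geometry of jets adapted to it.

Several ingredients come from earlier work. Packing time intervals by their activity is the starting point of~\cite{OAI}. The potential in Lemma~\ref{returns} is a form of Lov\'asz's lemma~\cite{Lov,KT}, and the sampling there follows Clarkson and Shor~\cite{CS}. Comparing nearby directions scale by scale, by means of entropy, is an idea from the projection theory of fractals~\cite{Hoch,Orp,Wu}, although we use no theorem from that area.

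\subsection{Outline}
Section~\ref{prelim} collects the background. Section~\ref{key} defines the extremal problem. Section~\ref{special} shows that two special kinds of example are not extremal, and Section~\ref{general} proves Theorem~\ref{main}. Section~\ref{apps} gives the applications, and Section~\ref{concl} concludes.

\section{Preliminaries}\label{prelim}
\paragraph{Polynomials and levels.}
Let $V$ be the space of real polynomials of degree at most $s$; we may assume $s\ge5$. For $u\in V$, write $u_l(t)=u^{(l)}(t)/l!$ and $\|u\|=\max_l|u_l(0)|$. Logarithms are to base $2$, and $\kappa$ denotes an arbitrarily small positive constant.

A \textit{system} is a finite set of continuous functions on $\mathbb{R}$, each made of at most $s$ pieces from $V$. We require that functions meet only in transversal crossings, and that no three meet at a point. Let $g(t)$ be the $k^{th}$ smallest value at time $t$. A \textit{vertex} is a crossing on the graph of $g$.

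It suffices to bound the number of vertices for systems. Indeed, restrict the given polynomials to a large bounded time range. Extend each graph by two steep segments and two high horizontal rays, and translate it vertically by a small generic amount. The new level has at least as many vertices as the original complexity, up to $O(n)$.

A function is \textit{active} in a closed interval $I$ if it equals $g$ somewhere in $I$. The \textit{activity} $n(I)$ is the number of such functions. Every other function stays strictly on one side of $g$ in $I$. So $g$ is still a level on $I$, possibly of another rank, after the inactive functions are deleted.

\paragraph{Entropy.}
We write $H$ for entropy and $I(\cdot\,;\cdot)$ for mutual information. Besides the chain rule and Pinsker's inequality, we use two standard facts. If $\sum_xq(x)\le C$, then $H(X)\le\E\log(1/q(X))+\log C$. If $X$ has law $\nu$, and $Y=y$ forces $X\in S_y$, then
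\begin{equation}\label{info}
I(X;Y)\ge\E\log\big(1/\nu(S_Y)\big).
\end{equation}

\paragraph{Decomposing metric spaces.}
A \textit{quasi-metric} satisfies the triangle inequality up to a constant factor. It is \textit{doubling} if each ball is covered by $O(1)$ balls of half the radius.

\begin{theorem}\label{MN}{\tt\cite{MN}}
For $0<\zeta<1$, every $N$-point metric space has a subset of at least $N^{1-\zeta}$ points whose metric is within a factor $O(1/\zeta)$ of an ultrametric.
\end{theorem}

\begin{theorem}\label{HK}{\tt\cite[Section 4]{HK}}
A doubling quasi-metric space has $O(1)$ sequences $(\mathcal D_i)_{i\in\mathbb Z}$ of nested partitions with the following properties, for some constant $\varrho<1$. The sets of $\mathcal D_i$ have diameter $O(\varrho^i)$. Every ball of radius at most $\varrho^{i+1}$ lies in a set of $\mathcal D_i$, for one of the sequences. The constants depend only on the quasi-metric and doubling constants.
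\end{theorem}

\begin{lemma}\label{diff}
Let $Y$ be a random point of a finite doubling quasi-metric space, let $X$ be a finite random variable, and let $K\ge2$ and $\sigma>0$. For each point $y$ and each power of two $r$, there is a set $G=G(y,r)$ of diameter $O(Kr)$ that contains the ball of radius $Kr$ about $y$, and a partition of $G$ into parts of diameter at most $r/K$, such that the following hold.
\begin{enumerate}
\item[(a)] Put $\pi_x=\Pr[X=x\mid Y\in G]$, and call $(y,r)$ \emph{settled} if
\[\sum_{\text{parts }P}\ \sum_x\big|\Pr[Y\in P,X=x]-\pi_x\Pr[Y\in P]\big|\le\sigma\Pr[Y\in G].\]
The expected number of $r$ for which $(Y,r)$ is not settled is $O(\sigma^{-2}H(X)\log K)$.
\item[(b)] For any event $F$ and any $c,\theta>0$, the probability that $\Pr[F\mid Y]\ge c$, while $F$ has conditional probability below $\theta$ in some $G(Y,r)$, is $O(\theta/c)$.
\end{enumerate}
\end{lemma}
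\begin{proof}
Take $G$ from Theorem~\ref{HK}, and let the parts be its descendants $e=O(\log K)$ generations later. Fix one of the sequences, and let $Y_i$ be the set of $\mathcal D_i$ containing $Y$. The chain rule gives $\sum_iI(X;Y_{i+e}\mid Y_i)\le eH(X)$. By Pinsker's inequality, an unsettled $G$ contributes $\Omega(\sigma^2\Pr[Y\in G])$ to this sum, which proves (a).

The maximal sets of the sequence in which $F$ has conditional probability below $\theta$ are disjoint. So $F$ has probability at most $\theta$ within their union, and (b) follows.\qed
\end{proof}

Suppose $(y,r)$ is settled, and $S$ is a set of outcomes with $Y\in G$ and $X=x$. Let $S'$ be the set of outcomes with $X=x'$ that share a part with an outcome of $S$. Comparing both sets with the union of the parts that meet $S$ gives
\begin{equation}\label{move}
\frac{\Pr[S]}{\pi_x}\le\frac{\Pr[S']}{\pi_{x'}}+\sigma\Pr[Y\in G]\Big(\frac1{\pi_x}+\frac1{\pi_{x'}}\Big).
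\end{equation}

\section{Key Lemmas: Exponents}\label{key}
A \textit{configuration} consists of a level $g$ of a system, numbers $n\ge D\ge2$, a set $\Gamma$ of $h$ polynomials of $V$, and \textit{marks} $(t_1,p_1),\dots,(t_N,p_N)$ such that
\[
t_1<\dots<t_N,\quad p_i\in\Gamma,\quad p_i(t_i)=g(t_i),\quad n([t_1,t_N])\le n,\quad n([t_i,t_{i+1}])\ge D.
\]
The polynomials of $\Gamma$ need not come from the system. We put $M=n/D$ and delete the functions that are inactive in $[t_1,t_N]$. Any subset of the marks is again a configuration.

\begin{lemma}\label{quad}
Every configuration has $N=O(M^2)$.
\end{lemma}
\begin{proof}
The functions active in $[t_i,t_{i+1}]$ start at distinct ranks, and each reaches rank $k$. A crossing changes two ranks by one, so the interval contains $\Omega(D^2)$ crossings. There are $O(n^2)$ crossings in all.\qed
\end{proof}

Let $\alpha$ be the infimum of those $b$ for which $N=O(M^b)$ holds for all configurations. Any time can be marked by a constant polynomial. Hence $[t_1,t_N]$ contains only $O((n/D')^{\alpha+\kappa})$ disjoint intervals of activity at least $D'\ge2$. Also, the vertices of a level form a configuration with $D=2$, so Theorem~\ref{main} follows from $\alpha\le1$.

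\medskip\noindent\textbf{Until the end of Section~\ref{general}, we assume that $\alpha=1+a$ with $0<a\le1$.}\medskip

Fix $0<\eta\le a/8$, small enough for Lemma~\ref{parallel}. Let $\psi$ be the infimum of those $b$ for which $N=O(M^bh^\eta)$ holds for all configurations.

\begin{lemma}\label{psi}
We have $\alpha-\eta\le\psi\le\alpha$. In particular, $\psi\ge1+7a/8$.
\end{lemma}
\begin{proof}
The upper bound is clear. For the lower bound, choose $\lceil M\rceil$ functions of the system at random. Each interval $[t_i,t_{i+1}]$ has a chosen function active in it with probability at least $1/2$. Place a new mark in every other such interval, using the pieces of the chosen functions. This gives a configuration with $\Omega(N)$ marks and $h=O(M)$.\qed
\end{proof}

A \textit{run} is a set of consecutive marks. Its \textit{hull} is the smallest interval containing their times. For a run $B$, let $n(B)$ be the activity of its hull, or $D$ if $B$ is a single mark. A polynomial \textit{meets} $B$ if it equals $g$ somewhere in the hull. The next lemma lets us apply the exponent $\psi$ to one range of scales at a time.

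\begin{lemma}\label{window}
Let $\mathcal B$ be a family of disjoint runs inside a run $A$, and let $\nu$ be a finitely supported distribution on $V$. Let $\nu(B)$ be the probability of meeting $B$. Suppose that $N=O(M^bh^\eta)$, with $b\ge0$, holds for all configurations whose times lie in the hulls of different members of $\mathcal B$ and whose polynomials lie in the support of $\nu$. Then
\begin{equation}\label{kraft}
\sum_{B\in\mathcal B}\nu(B)^\eta\big(n(B)/n(A)\big)^{b+\kappa}=O(1).
\end{equation}
Suppose further that $B\in\mathcal B$ and $\gamma\in V$ are random, that $\gamma$ has law $\nu$, and that $\gamma$ always meets $B$. With $\mathrm{cost}=\E\log(n(A)/n(B))$,
\begin{align}
H(B)&\le\eta I(\gamma;B)+(b+\kappa)\,\mathrm{cost}+O(1),\label{win}\\
H(B)&\le3\,\mathrm{cost}+O(1).\label{crude}
\end{align}
In particular, \eqref{kraft} and \eqref{win} always hold with $b=\psi$.
\end{lemma}
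\begin{proof}
Fix a power of two $M'\ge1$. Consider the runs with $n(A)/M'\le n(B)<2n(A)/M'$. A choice of one time from the hull of every third such run has gaps of activity at least $\max(2,n(A)/M')$. So there are $O(M'^2)$ such runs, by Lemma~\ref{quad}. Thus $\sum_B(n(B)/n(A))^3=O(1)$, which gives \eqref{crude}.

Among these runs, consider those with $2^{-l}\le\nu(B)<2^{1-l}$. Some $2^l$ polynomials drawn from $\nu$ meet at least half of them. So their number is $O(\min(M'^b2^{l\eta},M'^2))$. Multiplying by $2^{-l\eta}$ and summing over $l\ge0$ gives $O(M'^b\log 2M')$. Summing over $M'$ with weights $M'^{-b-\kappa}$ proves \eqref{kraft}. Finally, \eqref{win} follows from \eqref{kraft} and \eqref{info}.\qed
\end{proof}

\section{Two Special Cases}\label{special}
\subsection{Parallel polynomials}
Put $R=40s$. Let $I$ be an interval whose points have distances between $r_1>0$ and $r_2$ from a real point $\tau_0$. A finite set $\Lambda\subset V$ is \textit{parallel} on $I$ if, for some such $\tau_0,r_1,r_2$, no difference of two members has a complex zero $z$ with $r_1/R\le|z-\tau_0|\le Rr_2$. Vertical translates of one polynomial are an example. The members of a parallel set are vertically ordered on $I$.

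\begin{lemma}\label{tame}
Let $\Lambda$ be parallel on $I$, and let $f\in V\setminus\Lambda$. Call a closed subinterval of $I$ \emph{double} if it contains two zeros of $f-\gamma$, counted with multiplicity, for one $\gamma\in\Lambda$. Then $O(1)$ points pierce all the double intervals.
\end{lemma}
\begin{proof}
It suffices to bound the number of disjoint double intervals $J_i$, with polynomials $\gamma_i$. Take them minimal, so that $f$ meets no other member of $\Lambda$ in $J_i$. Each member is used at most $s$ times, so we may assume the $\gamma_i$ are distinct.

Assume $\tau_0=0$ and $I\subset[r_1,r_2]$. If a difference $u$ of two members has $e$ zeros of modulus below $r_1/R$, then on $[r_1,r_2]$
\[
\Big|\frac{u'}u-\frac e\tau\Big|\le\vartheta(\tau):=\frac{2s}R\Big(\frac{r_1}{\tau^2}+\frac1{r_2}\Big),\qquad\int_{r_1}^{r_2}\vartheta\le\frac1{10}.
\]
By Ramsey's theorem, we may assume that $e$ is the same for all pairs of the $\gamma_i$. Divide $f$ and all the $\gamma_i$ by $\tau^e$. Each difference of two $\gamma_i$ now varies by a factor of at most $\exp(1/10)$.

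Every large set of reals has an element from which many others, all on one side, lie at distances that at least double from each to the next. (Halve the range repeatedly, keeping the fuller half.) So if there are many $J_i$, we may assume, up to sign and renumbering, that $\gamma_0<\dots<\gamma_m$ with $m$ large, and that $d_i=(\gamma_i-\gamma_0)(r_1)$ satisfies $d_{i+1}\ge2d_i$.

Put $u=f-\gamma_0$. Rolle's theorem for $u/(\gamma_i-\gamma_0)$ gives $\tau_i\in J_i$ with $|u'(\tau_i)|\le\vartheta(\tau_i)|u(\tau_i)|$. This inequality defines $O(1)$ intervals, and on each of them $u$ varies by a factor of at most $\exp(1/10)$. But $f$ lies between $\gamma_{i-1}$ and $\gamma_{i+1}$ on $J_i$, so
\[\exp(-1/10)\,d_{i-1}\le u(\tau_i)\le\exp(1/10)\,d_{i+1}.\]
Hence $\tau_2,\tau_5,\tau_8,\dots$ lie in different intervals, and $m=O(1)$.\qed
\end{proof}

A \textit{return} is a closed subinterval of $I$ at both ends of which $g$ equals the same $\gamma\in\Lambda$. Its \textit{flux} is the number of functions of the system that meet $\gamma$ in it.

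\begin{lemma}\label{returns}
Let $\Lambda$ be parallel on $I$, let the system have $n$ functions, and let $E$ exceed a large constant.
\begin{enumerate}
\item[(a)] Any family of disjoint returns of flux greater than $E$ has size $O(n/E)$.
\item[(b)] Suppose a subinterval $J$ of a return of flux at most $E$ contains $q\ge1$ disjoint intervals of activity at least $10E$. Then $n(J)=\Omega(Eq^{1-\kappa})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Cut each function at its breakpoints and at the points given by Lemma~\ref{tame}. This makes $O(n)$ cuts. Between cuts, a function either follows a member of $\Lambda$ or crosses each member at most once, always in the same direction. Call it \textit{rising} there if it crosses some member upward. Let $P(t)$ count the rising functions above $g(t)$.

Let $t<t'$ be consecutive endpoints of the given returns, lying on $\gamma$ and $\gamma'$. Let $e$ be one more than the number of cuts in $[t,t']$. Ignore the $O(e)$ functions that have a cut in $[t,t']$ or lie on the level at $t$ or $t'$. Up to $O(e)$, as many functions pass from below the level to above it as pass the other way.

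If $\gamma\le\gamma'$, those passing up are rising. If $\gamma\ge\gamma'$, those passing down are not. In either case $P(t')-P(t)\ge-O(e)$. Across a return both statements apply, and $P(t')-P(t)\ge E/2-O(e)$. Since $0\le P\le n$, the number $q$ of returns satisfies $qE/2=O(n+q)$.

(b) Let $F^+$ and $F^-$ be the functions that stay above and below $\gamma$ during the return. At most $E$ functions are in neither set, and the level starts on $\gamma$. So whenever $f\in F^+$ is on the level, fewer than $E$ functions of $F^+$ are below it. The symmetric statement holds for $F^-$.

Sample the functions active in $J$ with probability $1/E$. Consider the lower envelope of the sample from $F^+$ and the upper envelope of the sample from $F^-$. Each of the $q$ intervals has at least $9E$ active functions in $F^+\cup F^-$. Each of these appears on its envelope in that interval with probability at least $1/(3E)$. So in expectation at least three functions appear there, and the interval contains at least one envelope vertex. By the Davenport--Schinzel bound~\cite{SA}, the expected total number of envelope vertices is $O((n(J)/E)^{1+\kappa})$.\qed
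\end{proof}

\begin{lemma}\label{parallel}
Let $\eta$ be small enough in terms of $a$, and put $\psi_P=\alpha-\eta-\eta a/4<\psi$. Then $N=O(M^{\psi_P}h^\eta)$ whenever $h>M^{1+a/2}$, and whenever $\Gamma$ is parallel on $[t_1,t_N]$.
\end{lemma}
\begin{proof}
If $h>M^{1+a/2}$, use $N=O(M^{\alpha+\eta a/4})$. Otherwise we show $N=O(M^{\alpha-c})$ for some $c>0$ depending only on $a$, and take $\eta\le c/2$.

Suppose $N\ge M^{\alpha-c}$ with $M$ large. Put
\[r_0=\lceil2/a\rceil,\qquad m=\lceil16(r_0+1)/a\rceil,\qquad b=\lfloor N^{1/m}\rfloor,\qquad T=\lceil b^{a/16}\rceil.\]
Keep $b^m$ marks, and arrange them in a complete $b$-ary tree of runs. By the definition of $\alpha$, each run of depth $r<m$ has activity at least
\[D_r=\Omega\big(Db^{(m-r)/(\alpha+c)}\big)=nM^{-r/m+O(c)}.\]
For $r_0\le r\le m-2$, call a mark \textit{repeated at depth $r$} if its polynomial is used in at least $T$ children of its run of depth $r$. At most $hb^{r_0+1}T^m\le M^{1+3a/4+O(c)}=o(N)$ marks are never repeated.

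A mark repeated at depth $r$ lies in the return between the first and last uses of its polynomial in its run. This return contains at least $T-2$ complete children.

Suppose first that its flux exceeds $D_{r+1}/10$. By Lemma~\ref{returns}(a), only $M^{(r+1)/m+O(c)}$ of the $b^r=M^{\alpha r/m+O(c)}$ runs contain such a return. Since $ar\ge2$, this is a fraction at most $M^{-1/m+O(c)}$.

Otherwise, by Lemma~\ref{returns}(b), any $T-2$ consecutive complete children in the return have a hull of activity $\Omega(D_{r+1}T^{1-c})$. At most $b^{r+1}T^{-\alpha}M^{O(c)}$ such hulls are disjoint. Every mark of this kind is within $O(T)$ children of a maximal disjoint family of them. So these marks form a fraction at most $T^{-a}M^{O(c)}$.

For small $c$ we have accounted for only $o(N)$ marks, a contradiction.\qed
\end{proof}

\subsection{Lacunary times}
A configuration is \textit{$\Delta$-lacunary} if, for some $\tau_0$ that is not one of its times, each range $2^i\le|t-\tau_0|<2^{i+1}$ contains at most $\Delta$ of its times.

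\begin{lemma}\label{lacunary}
There is $\psi_L<\psi$ such that $N=O(\Delta M^{\psi_L}h^\eta)$ for all $\Delta$-lacunary configurations.
\end{lemma}
\begin{proof}
At the cost of a factor $2\Delta$, assume that $\tau_0=0$, the times are positive, and each range contains at most one. By Lemma~\ref{parallel}, assume $h\le M^{1+a/2}$. Put $T=\lceil M^{a/20}\rceil$. Split the marks into runs of $T$ marks, discarding fewer than $T$. The \textit{zone} of a run with hull $[r_1,r_2]$ is $[r_1/R,Rr_2]$. Each dyadic range meets $O(1)$ zones.

For $p\in\Gamma$, let $m_l(p,r)$ count the $q\in\Gamma$ with $|q_l(0)-p_l(0)|\le r$. A power of two $r$ is \textit{$l$-visible} for $p$ if
\[m_l(p,8sr)\ge(1+1/T)\,m_l(p,r/8s).\]
There are $O(T\log M)$ such $r$. For $T^i\le h$, let $r_l(p,i)$ be the least $r\ge0$ with $m_l(p,r)\ge T^i$. The \textit{color} of $p$ at $t>0$ is the relative order of the numbers $r_l(p,i)t^l$. There are $O(1)$ colors.

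Call $t$ \textit{special} for $p$ if the color of $p$ changes at $t$, or if $rt^l=r't^{l'}$ for some $l\ne l'$, $l$-visible $r$, and $l'$-visible $r'$. Discard a mark if its polynomial has a special value within a factor $2s$ of its zone. In all we discard
\[O(hT^3\log^2M)=O(M^{1+7a/10}h^\eta)\]
marks, and $1+7a/10<\psi$.

We claim that the remaining polynomials of one run and one color are parallel. Suppose that $u=p-q$ has a zero whose modulus $t$ lies in the zone. Then two nonzero terms $|u_l(0)|t^l$ and $|u_{l'}(0)|t^{l'}$ are within a factor $s$ of each other. Round $|u_l(0)|$ and $|u_{l'}(0)|$ down to powers of two, $r$ and $r'$. As $p$ has no special value near $t$, either $r$ is not $l$-visible for $p$ or $r'$ is not $l'$-visible for $p$. The same is true of $q$.

If $r$ is not $l$-visible for $p$, then $T\,m_l(q,x)<m_l(p,x)$ for all $x\in[r/8s,r/4]$. So it cannot fail to be visible for both. We may therefore assume that $r$ fails for $p$ and $r'$ fails for $q$. Choose $w$ with $wt^{-l}\in[r/8s,r/4]$ and $wt^{-l'}\in[r'/8s,r'/4]$. Then for some $i$ and $i'$,
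\[
r_l(p,i)t^l\le w<r_l(q,i)t^l,\qquad r_{l'}(q,i')t^{l'}\le w<r_{l'}(p,i')t^{l'}.
\]
So $p$ and $q$ have different colors, which proves the claim.

Let the run $B$ use $h(B)$ polynomials. By Lemma~\ref{parallel}, it has $O((n(B)/D)^{\psi_P}h(B)^\eta)$ remaining marks. Also $n(B)/D=\Omega(T^{1/2})$, by Lemma~\ref{quad}. Apply \eqref{kraft} with $\nu$ uniform on $\Gamma$. The number of remaining marks is then $O(T^{-(\psi-\psi_P)/2}M^{\psi+\kappa}h^\eta)$.\qed
\end{proof}

\section{The General Case}\label{general}
A configuration with hull $I=[t_1,t_N]$ has \textit{order at most $j$} if each difference of two members of $\Gamma$ has at most $j$ complex zeros within distance $3R|I|$ of $I$. Define $\psi^{(j)}$ like $\psi$, using only these configurations. Order $0$ implies that $\Gamma$ is parallel, so $\psi^{(0)}\le\psi_P<\psi=\psi^{(s)}$. Fix the least $j$ with $\psi^{(j)}=\psi$; then $j\ge1$.

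Fix a small $\zeta>0$. There are configurations of order at most $j$, with $M$ arbitrarily large, such that $N\ge M^{\psi-\zeta}h^\eta$. Take one, rescale its hull to $[0,1]$, and put $\ell=\log M$. Lemma~\ref{parallel} gives $h\le M^{1+a/2}$.

From now on, constants may depend on $\zeta$. The exceptions are $c_1$, $c_2$, $\mu$, $\lambda$, and the constants in $O(\zeta)$. The notation $o(\cdot)$ refers to $M\to\infty$.

\subsection{A shallow tree of runs}
\begin{lemma}\label{tree}
We can discard marks, keeping $N\ge M^{\psi-O(\zeta)}h^\eta$, so that the rest are the leaves of a binary tree of runs of depth $O(\ell)$ with the following properties. Each node $A$ has a \emph{size} $\delta(A)\le1$, which is at least the length of its hull and is $0$ for a leaf. The two children of $A$ have sizes at most $\frac23\delta(A)$, and their hulls are at distance at least $\delta(A)/\Delta$, where $\Delta$ is a constant.
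\end{lemma}
\begin{proof}
Apply Theorem~\ref{MN} to the times. In the resulting subset, the largest gap of any run is at least a constant fraction of its hull. So each run with two or more marks has a gap of at least $1/\Delta$ times its hull that meets the middle third of the hull. Split there recursively, and let $\delta(A)$ be the length of the hull. It remains to reduce the depth.

Let $L$ be a large constant. Decompose the tree into heavy paths. A \textit{drop} is a step to a child that has less than a $1/L$ fraction of its parent's marks. A path from the root has at most $\log N$ light steps, of which at most $\log N/\log L$ are drops. Keep the marks with the most common pattern of drops among their light steps. For large $L$, this loses a factor of at most $M^\zeta$.

Choose a kept mark $(t,p)$ uniformly at random. Let $A_0$ be the root. Let $A_{2i-1}$ be the top of the heavy path that its $i^{th}$ drop leaves, and let $A_{2i}$ be the node that this drop enters. End the sequence with the leaf.

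The possible values of each $A_i$ are disjoint. Given $A_{2i-1}$, the possible $A_{2i}$ hang from a single heavy path. So times chosen from their hulls are $O(\log\Delta)$-lacunary about the leaf of that path. Apply \eqref{win} to each step, with $\gamma=p$, using Lemma~\ref{lacunary} for the even steps. The information terms sum to at most $\log h$, and the costs sum to at most $\ell$. The additive constants sum to at most $\zeta\ell$ when $L$ is large. Therefore
\[
(\psi-O(\zeta))\ell+\eta\log h\le\eta\log h+(\psi+O(\zeta))\ell-(\psi-\psi_L)\sum_{i\text{ even}}\mathrm{cost}_i .
\]
So the even steps have total cost $O(\zeta)\ell$. By \eqref{crude}, they also have total entropy $O(\zeta)\ell$.

Below each $A_{2i-1}$, keep just one $A_{2i}$, chosen at random with its conditional probability. By Jensen's inequality, some choice keeps a fraction $M^{-O(\zeta)}$ of the marks. Contract the nodes that have one child. Each heavy path now has at most one drop leaving it. At every other branching node, both children had at least a $1/L$ fraction of the marks, and a path has $O(L\log N)$ such nodes. So the depth is $O(\ell)$.\qed
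\end{proof}

\subsection{Conflicts}
For a mark, let $U$ be the first node on its path with at most $M^{a/8}$ marks. There are $O(\ell NM^{-a/8})$ larger nodes, so only $o(N)$ marks have $|U|<M^{a/16}$. We give these marks no conflicts and ignore them in this subsection.

Two other marks \textit{conflict} if they have the same $U$, and the difference $u$ of their polynomials is nonzero and has at least $j$ zeros within distance $3R|I|$ of the hull $I$ of $U$. The \textit{scale} of the conflict is the power of two $\rho$ with $\rho\le\|u\|<2\rho$.

\begin{lemma}\label{indep}
There is $c_1>0$ such that any set of marks without a conflict has size at most $NM^{-c_1}$.
\end{lemma}
\begin{proof}
Its marks in $U$ form a configuration of order at most $j-1$. So there are $O((n(U)/D)^{\psi^{(j-1)}+\kappa}h(U)^\eta)$ of them, where $U$ uses $h(U)$ polynomials. By Lemma~\ref{quad}, $n(U)/D=\Omega(M^{a/32})$. Sum over $U$ using \eqref{kraft}, with $\nu$ uniform on $\Gamma$. The total is
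\[O\big(M^{\psi+\kappa-(\psi-\psi^{(j-1)})a/32}h^\eta\big).\]
So $c_1=(\psi-\psi^{(j-1)})a/64$ works when $\zeta$ is small.\qed
\end{proof}

To describe conflicts, define the norms
\[\|u\|_{t,\delta}=\max_l|u_l(t)|\,\delta^{-\max(j-l,0)}.\]
They decrease as $\delta$ grows. For $\delta\le1$, they change by only a constant factor when $t$ moves by $\delta$. Fix a time $t_A$ in each internal node $A$, and write $\|u\|_A=\|u\|_{t_A,\delta(A)}$. On the hull of $A$,
\begin{equation}\label{sup}
|u|\le(s+1)\,\delta(A)^j\,\|u\|_A.
\end{equation}
An ancestor $A$ of $U$ is \textit{inner} if it is at least $\log\ell$ steps from both $U$ and the root. Then $\delta(A)=o(1)$ and $\delta(U)=o(\delta(A))$.

In a conflict, $u$ has exactly $j$ zeros within $O(\delta(U))$ of $U$, and no other zeros within $3R$ of $[0,1]$. So if $U$ has an inner ancestor and $t$ is in the hull of $U$, then
\begin{equation}\label{jets}
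|u_j(t)|=\Theta(\rho),\qquad u_l(t)=O(\rho\,\delta(U)^{j-l})\quad(l<j).
\end{equation}
By Taylor's formula, for each inner $A$,
\begin{equation}\label{locate}
\|u\|_A=\Theta(\rho),\qquad t_A-\frac{u_{j-1}(t_A)}{j\,u_j(t_A)}=t+o(\delta(A)).
\end{equation}

\begin{lemma}\label{few}
After ignoring $o(N)$ more marks, the conflicts of each mark have only $O(\ell)$ different scales.
\end{lemma}
\begin{proof}
Let $C$ be large in terms of $\Delta$. Call $(A,\rho)$ \textit{quiet} for $q\in\Gamma$ if, in the norm $\|\cdot\|_A$, more than half of the members of $\Gamma$ within $C\rho$ of $q$ are within $\rho/C$ of it. For each $A$ and $q$, only $O(\ell)$ scales are not quiet. Call $\rho$ \textit{loud} for a mark with polynomial $q$ if $(A,\rho)$ is not quiet for more than $\xi\ell$ ancestors $A$ of $U$. Here $\xi$ is a small constant. Each mark has $O(\ell/\xi)$ loud scales.

Ignore a mark $(t,p)$ if it conflicts with a mark for which the scale of the conflict is not loud. It remains to count the ignored marks.

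Let $q$ be the polynomial of the other mark, and let $A$ be inner with $(A,\rho)$ quiet for $q$. The ball of radius $\rho/C$ about $q$ holds most of the members of $\Gamma$ within $C\rho/2$ of $p$. This has two consequences. First, the number of members near $p$ at least doubles between the radii $\rho/C$ and $C\rho/2$. So $p$ and $A$ leave only $O(\ell)$ choices for $\rho$. Second, $p$, $A$, and $\rho$ determine $q$ up to $2\rho/C$. By \eqref{locate}, they determine $t$ up to $O(\delta(A)/C)$, and hence the child of $A$ that contains $t$.

Given $p$, we can therefore find $U$ from its depth, the positions of at most $2\xi\ell$ exceptional ancestors, the turns at those ancestors, and one of $O(\ell)$ choices of $\rho$. For small $\xi$ there are at most $M^{a/16}$ possibilities. So we ignore at most $hM^{a/16}M^{a/8}=o(N)$ marks.\qed
\end{proof}

For a mark $\omega=(t,p)$, the \textit{box} $(\omega;\delta,\rho)$ is the set of all marks $(t',p')$, ignored or not, with $|t'-t|\le\delta$ and $\|p'-p\|_{t,\delta}\le\rho$. It grows with both $\delta$ and $\rho$. Given $K_2$ and $\theta$, call $(A,\rho)$ \textit{regular} for $\omega$ if the box $(\omega;\delta(A)/K_2,\rho/K_2)$ holds at least a $\theta$ fraction of the box $(\omega;K_2\delta(A),K_2\rho)$.

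\begin{lemma}\label{good}
There is $c_2>0$ with the following property. For all $K_2\ge2$ and $\xi>0$, there is $\theta>0$ such that all but $o(N)$ marks $\omega$ have at least $c_2\ell$ \emph{good} scales. Here $\rho$ is good if $\omega$ conflicts at scale $\rho$ with a \emph{partner} $\omega'$, and $(A,\rho)$ is regular for both marks for all but $2\xi\ell$ ancestors $A$ of $U$.
\end{lemma}
\begin{proof}
We may decrease $\xi$. Write the ratio of the sizes of the two boxes as a product of two factors, one for changing $\rho$ and one for changing $\delta$. Boxes have between $1$ and $N$ marks, so these factors telescope. For fixed $A$, the first factor exceeds $\theta^{-1/2}$ for $O(\ell\log K_2/\log(1/\theta))$ scales. For fixed $\rho$, the second factor exceeds $\theta^{-1/2}$ for at most that many ancestors.

Call $\rho$ \textit{bad} for a mark if $(A,\rho)$ is irregular for more than $\xi\ell$ ancestors. For small $\theta$, each mark has at most $\xi\ell$ bad scales. A conflict whose scale is bad for neither mark is good for both.

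Let $Y$ be the set of marks that are not ignored and have fewer than $c_2\ell$ good scales. For each $\rho$, tile $V$ by cubes of side $\rho/2$ in the norm $\|\cdot\|$. Two polynomials in conflict at scale $\rho$ lie in different cubes of a block of $9^{s+1}$ cubes centered at either of them. Independently give each cube a random priority, and flag it with probability $\beta$. A mark of $Y$ \textit{survives} if the following hold at each scale at which it has a conflict within $Y$.
\begin{itemize}
\item No other cube of its block is flagged.
\item If the scale is bad for it, then its own cube is flagged.
\item If the scale is good for it, then its cube has the highest priority in its block.
\end{itemize}
No two survivors conflict. By Lemma~\ref{few}, a mark survives with probability at least
\[9^{-(s+1)c_2\ell}\,(1-\beta)^{O(\ell)}\,\beta^{\xi\ell}.\]
Choose $c_2$ in terms of $c_1$ and $s$, then $\beta$, and then $\xi$, so that this is at least $M^{-c_1/2}$. Lemma~\ref{indep} gives $|Y|\le NM^{-c_1/2}$.\qed
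\end{proof}

\subsection{Flat cells}
Let $K$ be a large power of two, and let $A$ be an internal node with $\delta=\delta(A)$. The \textit{classes} of $A$ are its maximal descendants of size at most $\delta/K$. There are $O(K)$ of them, and each is at distance at least $\delta/(K\Delta)$ from all other marks.

Take a translated dyadic grid of cubes for the norm $\|\cdot\|$, called the \textit{root grid}, and another for each norm $\|\cdot\|_A$. For the node $A$, a \textit{cell of side $r$} is the intersection of a cube of side $r$ in the grid of $A$ with a root cube of side $r/K^2$. Cells are nested.

Fix $\lambda>0$. Let $\Theta$ be a class and $Q$ a cell of side $r$, and consider the marks of $\Theta$ whose polynomials lie in $Q$. We call $(\Theta,Q)$ \textit{flat} if there are such marks and, for every $\tau$ in the hull of $\Theta$ and every $y$, at most a $K^{\lambda-1}$ fraction of them have
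\[|p(\tau)-y|\le7(s+1)\,r\delta^j/K.\]

\begin{lemma}\label{flat}
If $K$ is large enough, there are grids and a depth such that at least $c_3N$ marks lie in at least $c_2\ell/4$ flat pairs of their ancestor of that depth. The constant $c_3>0$ does not depend on $K$.
\end{lemma}
\begin{proof}
Choose powers of two $K\ll K_1\ll K_2$. Then choose $\theta$ from Lemma~\ref{good} with $\xi=a/1000$, and finally a small $\sigma>0$. Translate the grids at random.

\paragraph{Triples.}
For a uniformly random mark,
\[H(U\mid p)\ge\log N-a\ell/8-\log h\ge a\ell/5.\]
The left side is the expected sum, over the proper ancestors $A$ of $U$, of the entropy of the turn at $A$ given $A$ and $p$. Call $A$ \textit{open} for the mark if both turns have conditional probability at least $c_0$. For a small constant $c_0$, the other ancestors contribute at most $a\ell/10$. So there are at least $a\ell N/11$ pairs $(\omega,A)$ in which $\omega$ has $c_2\ell$ good scales and $A$ is open for $\omega$.

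Fix $\lceil c_2\ell\rceil$ good scales for each such $\omega$, and consider the resulting triples $(\omega,A,\rho)$. Write $\omega=(t,p)$ and $\delta=\delta(A)$, and let $\omega'=(t',q)$ be the partner. Let $\Theta_0$ be the class of $\omega$, and let $Q$ be the cell of side $K\rho$ containing $p$.

We show that, in expectation, $(\Theta_0,Q)$ is flat for at least half of the triples. Then, for some grids, a third of the pairs $(\omega,A)$ have at least $c_2\ell/4$ flat cells. The lemma follows because there are $O(\ell)$ depths.

\paragraph{Two applications of Lemma~\ref{diff}.}
Let $W$ and $X_0$ be the root cubes of sides $K\rho$ and $\rho/K$ that contain $p$. In both applications, the parameters of Lemma~\ref{diff} are $K_1$ and $\sigma$.

First take a random mark of $A$. Let $Y$ be its polynomial and $X$ its class. The distance between polynomials $f$ and $f'$ is the larger of $\|f-f'\|_A$ and the side of the smallest root cube containing both. This is a doubling metric. Let $G$ be the set of marks given by the lemma for $p$ and radius $\rho$.

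Next take a random mark with polynomial in $W$. Let $Y$ be the mark, and let $X$ be the root cube of side $\rho/K$ containing its polynomial. The distance from $(\tau,f)$ to $(\tau',f')$ is
\[
\max\Big\{|\tau-\tau'|,\ \max_{l<j}\big(|(f'-f)_l(\tau)|/K\rho\big)^{1/(j-l)}\Big\},
\]
symmetrized by taking the larger of the two values. All Taylor coefficients of $f'-f$ on $[0,1]$ are $O(K\rho)$, so Taylor's formula shows that this is a quasi-metric. It is also doubling. Indeed, in a ball of radius $r$ about $(\tau,f)$, the numbers $(\tau'-\tau)/r$ and $(f'-f)_l(\tau')/(K\rho r^{j-l})$, for $l<j$, are bounded. Two marks for which these numbers agree up to a small constant are within $r/2$. Let $G'$ be the set given by the lemma for $\omega$ and radius $\delta$, rounded up to a power of two.

\paragraph{Typical triples.}
Put $\|u\|^*=\max(\|u\|_A,K^2\|u\|)$, and let $C$ be a large constant depending on $s$. Each of the following fails, in expectation, for at most a tenth of the triples.
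\begin{enumerate}
\item[(i)] $A$ is inner, and $(A,\rho)$ is regular for both $\omega$ and $\omega'$. This follows from Lemma~\ref{good}.
\item[(ii)] $W$ contains the $\|\cdot\|$-ball of radius $3\rho$ about $p$, and $Q$ contains the $\|\cdot\|^*$-ball of radius $K\rho/C$ about $p$. This fails with probability $O(1/K+1/C)$.
\item[(iii)] The number of marks of $\Theta_0$ whose polynomials are within $\|\cdot\|^*$-distance $3K\rho$ of $p$ is at most $K^{\lambda/2}$ times the number within $K\rho/C$. By telescoping, this fails for $O(\ell/\log K)$ scales per pair $(\omega,A)$.
\item[(iv)] Both applications are settled. In the first, $H(X)=O(\log K)$ for each of $O(\ell)$ depths. In the second, the entropies $H(X\mid W)$ sum over $\rho$ to $O(\ell\log K)$. So Lemma~\ref{diff}(a) leaves $O(\ell N)$ exceptions among $\Omega(\ell^2N)$ triples.
\item[(v)] The child of $A$ not containing $\omega$ holds at least a small constant fraction of $G$. This follows from Lemma~\ref{diff}(b), since $A$ is open.
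\end{enumerate}
Fix a triple that satisfies all five conditions.

The large boxes of $\omega$ and $\omega'$ in the definition of regularity both contain $G$ and $G'$. The small box of $\omega$ lies in $G\cap G'\cap\Theta_0$, and its polynomials lie in $X_0$. The small box of $\omega'$ lies in $G'$, and its polynomials lie in at most $2^{s+1}$ root cubes of side $\rho/K$. Let $X_1\subset W$ be the fullest of these cubes. Let $\Theta_1$ be the class of the other child of $A$ that has the most marks in $G$.

Let $\pi_i$ be the fraction of $G$ in $\Theta_i$, and let $\pi_i'$ be the fraction of $G'$ with polynomial in $X_i$. By (i) and (v), these four numbers are bounded below by constants that do not depend on $\sigma$.

\paragraph{The two moves.}
Put $w=\rho\delta^j$ and $x=(q-p)_j(t)$. By \eqref{jets}, $|x|=\Theta(\rho)$. Fix times $\tau_i\in\Theta_i$, so that $|\tau_0-\tau_1|\ge\delta/\Delta$.

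Moving within a part of $G$ keeps the root cube of side $\rho/K$. It changes the polynomial by at most $\rho/K_1$ in $\|\cdot\|_A$, and hence by $O(w/K)$ on the hull of $A$.

Moving within a part of $G'$ keeps the class. Suppose such a move starts at a time in $\Theta_i$, takes a polynomial of $X_0$ to one of $X_1$, and adds $u$. At the starting time, $u_l=O(\rho\delta^{j-l}/K)$ for $l<j$, $u_j=x+O(\rho/K)$, and $u_l=O(\rho)$ for $l>j$. Hence $\|u\|_A=O(\rho)$, and on the hull of $A$
\[u(\tau)=x(\tau-\tau_i)^j+O(w/K).\]
A move from $X_1$ to $X_0$ subtracts a polynomial of the same form.

Now make four moves, alternating between $G'$ and $G$:
\[
(\Theta_0,X_0)\to(\Theta_0,X_1)\to(\Theta_1,X_1)\to(\Theta_1,X_0)\to(\Theta_0,X_0).
\]
Together they change the polynomial by $O(\rho)$ in $\|\cdot\|_A$. At every $\tau$ in the hull of $\Theta_0$, they change its value by
\[-x(\tau_0-\tau_1)^j+O(w/K).\]
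For large $K$ this has a fixed sign, say positive, and is at least some $w'=\Omega(w)$. None of the constants in these estimates depends on $K$.

Let $S^*$ be the set of marks $(\cdot,f)$ of $\Theta_0$ with $f\in X_0$ and $\|f-p\|_A\le3K\rho$. It contains the small box of $\omega$, so $|S^*|\ge\theta\max(|G|,|G'|)$. For $r\le2K\rho$, put
\[S(r,y)=\{(\cdot,f)\in S^*:\ \|f-p\|_A\le r,\ f(\tau)\ge y\}.\]
All marks reached from this set by the moves lie in $G\cap G'$. Apply \eqref{move} four times. The factors $\pi'_0/\pi'_1$, $\pi_0/\pi_1$, $\pi'_1/\pi'_0$, and $\pi_1/\pi_0$ cancel. So for small $\sigma$,
\[|S(r,y)|\le|S(r+O(\rho),y+w')|+|S^*|/K.\]
Choose $r\in[K\rho,2K\rho]$ so that the shell between $r$ and $r+O(\rho)$ holds $O(|S^*|/K)$ marks of $S^*$. Then only $O(|S^*|/K)$ marks of $S^*$ have $\|f-p\|_A\le K\rho$ and $y\le f(\tau)<y+w'$. If the sign is negative, use $f(\tau)\le y$ instead.

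An interval of length $14(s+1)w$ is covered by $O(1)$ intervals of length $w'$. By (ii) and (iii), $(\Theta_0,Q)$ has at least $K^{-\lambda/2}|S^*|$ marks. So it is flat when $K$ is large.\qed
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Choose $\kappa,\mu>0$ with $(1-\mu)(\psi_P+\kappa)+3\mu\le\psi$, and put $\lambda=\mu/2$. Take the grids and the depth from Lemma~\ref{flat}, and let $F$ be the set of marks described there. Choose $(t,p)$ uniformly from $F$. Let $A$ be its ancestor of that depth, $\delta=\delta(A)$, and $\Theta$ its class. Below, the constants in $O(\cdot)$ do not depend on $K$.

\paragraph{Cells.}
Scan the cells containing $p$ from large to small. Very large cells are not flat, so there is a first flat one. On reaching a flat cell of side $r$, record it and its subcell of side $r/K$ containing $p$, and resume below that subcell. We obtain cells $Q_1\supset\dots\supset Q_{2J}$, where $J=\lfloor c_2\ell/(4\log K+4)\rfloor$ and the odd-numbered cells are flat. Put $Q_{2J+1}=p$. Given $\Theta$, each $Q_i$ determines the earlier ones.

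Let $w_i$ be $(s+1)\delta^j$ times the side of $Q_i$. By \eqref{sup}, two polynomials of $Q_i$ differ by at most $w_i$ on the hull of $A$.

\paragraph{Runs.}
Put $B_0=\Theta$. For $1\le i\le2J$, let $B_i$ be the first node on the path of the mark, at or below $\Theta$, on whose hull $g-p$ has oscillation less than $6w_i$. Let $B_{2J+1}$ be the leaf.

Let $Z$ list the depths of $B_1,\dots,B_{2J}$. It is a monotone sequence of $2J$ integers of size $O(\ell)$, so $H(Z)=O(J\log\log K)$. Put $\Psi_0=0$ and
\[
\Psi_i=I(Q_i;B_i,Z\mid\Theta),\qquad H_i=H(B_i\mid B_{i-1},Z),\qquad\mathrm{cost}_i=\E\log\frac{n(B_{i-1})}{n(B_i)}.
\]
Both sequences are nested, so the chain rule gives
\begin{equation}\label{incr}
\Psi_i-\Psi_{i-1}\ge I(Q_i;B_i\mid B_{i-1},Z),\qquad
\Psi_i-\Psi_{i-1}\ge I(Q_i;B_i\mid Q_{i-1},\Theta).
\end{equation}
To bound $H_i$ for $i\le2J$, condition on $B_{i-1}$ and $Z$. There is nothing to bound if $Z$ says that $B_i=B_{i-1}$. Otherwise we apply Lemma~\ref{window} to the parent $B_i^+$ of $B_i$, at the price of one bit. The possible parents are disjoint, since they have the same depth. On the hull of $B_i^+$, the function $g-p$ vanishes at $t$ and has oscillation at least $6w_i$.

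\paragraph{Odd steps.}
The range of $g-p$ on $B_i^+$ contains $[0,3w_i]$ or $[-3w_i,0]$. So a fixed polynomial of $Q_i$, shifted by $2w_i$ up or down, meets $B_i^+$. This polynomial is determined by $\Theta$, $Q_i$, and one bit. By \eqref{win} and \eqref{incr},
\begin{equation}\label{odd}
H_i\le\eta(\Psi_i-\Psi_{i-1})+(\psi+\zeta)\,\mathrm{cost}_i+O(1).
\end{equation}
The same bound holds for $i=2J+1$, using $p$ itself.

\paragraph{Even steps.}
Here $w_{i-1}=Kw_i$. Choose $\gamma\in V$ to minimize the oscillation $O_\gamma$ of $g-\gamma$ on the hull of $B_{i-1}$. Then $O_\gamma<6Kw_i$, and $p-\gamma$ has oscillation less than $12Kw_i$ there.

Call $B_i^+$ \textit{short} if its hull is at most a $c/K$ fraction of the hull of $B_{i-1}$, for a small constant $c$. By Markov's inequality for polynomials, $p-\gamma$ has oscillation at most $3w_i$ on a short parent. So $g-\gamma$ has oscillation at least $3w_i>O_\gamma/2K$ there. Hence all short parents are met by $2K+1$ equally spaced vertical translates of $\gamma$. There are only $O(K)$ other parents, and each is met by some translate.

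These $O(K)$ translates are parallel. By Lemma~\ref{parallel} and \eqref{win},
\[H_i\le\eta\log K+(\psi_P+\kappa)\,\mathrm{cost}_i+O(1).\]
Average this with \eqref{crude}, using the weights $1-\mu$ and $\mu$:
\begin{equation}\label{even1}
H_i\le(1-\mu)\eta\log K+\psi\,\mathrm{cost}_i+O(1).
\end{equation}

On the other hand, let $\tau$ be the first time of $B_i$. Every $f\in Q_i$ has $|f(\tau)-g(\tau)|\le7w_i$. The pair $(\Theta,Q_{i-1})$ is flat, so at most a $K^{\lambda-1}$ fraction of its marks satisfy this inequality. Let $z$ be the fraction of its marks that lie in $F$. The possible pairs are disjoint, so $\E(1/z)\le1/c_3$. By \eqref{info}, \eqref{incr}, and Jensen's inequality,
\[\Psi_i-\Psi_{i-1}\ge\E\log(zK^{1-\lambda})\ge(1-\lambda)\log K-\log(1/c_3).\]
With \eqref{even1}, this gives
\begin{equation}\label{even}
H_i\le\eta(\Psi_i-\Psi_{i-1})+\psi\,\mathrm{cost}_i-\tfrac12\mu\eta\log K+O(1).
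\end{equation}

\paragraph{Summing.}
Apply \eqref{win} once more, to the step from the root to $\Theta$, with $\gamma=p$. All the costs together sum to at most $\ell$, and $I(p;\Theta)+\Psi_{2J+1}\le H(p)\le\log h$. Adding \eqref{odd} and \eqref{even},
\begin{align*}
\log|F|&\le H(\Theta)+H(Z)+\sum_iH_i\\
&\le\eta\log h+(\psi+\zeta)\ell-J\big(\tfrac12\mu\eta\log K-O(\log\log K)\big)+O(1).
\end{align*}
For large $K$, the subtracted term is at least $\mu\eta c_2\ell/10$. But Lemmas~\ref{tree} and~\ref{flat} give $\log|F|\ge\eta\log h+(\psi-O(\zeta))\ell$. The number $\mu\eta c_2$ does not depend on $\zeta$, so this is a contradiction when $\zeta$ is small. Therefore $\alpha\le1$.\qed

\section{The Applications}\label{apps}
\subsection{Numbers of Changes}
\begin{theorem}\label{changes}
For $n$ moving points in $\mathbb{R}^d$ and any $k$, the $k$-NNG and the $k$-SYG change $O(n^{2+\eps})$ times. So does the pair of points that realizes the $k^{th}$ smallest distance.
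\end{theorem}
\begin{proof}
Apply Theorem~\ref{main} to the $n-1$ squared distances from each point, and to the $\binom n2$ squared distances between all pairs. For the $k$-SYG, use the bound $O(n\phi(n))$ of~\cite[Lemma 5.5]{RAKW}.\qed
\end{proof}

The bound for the $k$-NNG is nearly tight for every $k<n/2$. Let $n/2$ points start far away and pass, one at a time, by $n/2$ stationary points on a line. Each moving point then enters the neighbor set of each stationary point.

\subsection{Kinetic Selection and All $k$-Nearest Neighbors}
We use kinetic tournament trees~\cite[Theorem 3.1]{AKS}. A tournament of size at most $n$ that undergoes $m\ge n$ insertions and deletions generates $O(m\polylog n)$ events. Each event or update takes $O(\log^2n)$ time, and each element is in $O(\log n)$ certificates.

\begin{theorem}\label{select}
The $k^{th}$ smallest of $n$ moving numbers can be maintained by a responsive, compact, and local KDS that processes $O(n^{1+\eps})$ events.
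\end{theorem}
\begin{proof}
Use the standard pair of tournaments. One keeps the maximum of the $k$ smallest numbers, and the other keeps the minimum of the rest. One more certificate compares the two winners. When it fails, we exchange them. Each exchange is a vertex of the $k$-level, so $m=O(n^{1+\eps})$ by Theorem~\ref{main}.\qed
\end{proof}

\begin{theorem}
For $n$ moving points in $\mathbb{R}^d$ and any $k$, there is a KDS that maintains the set of $k$ nearest neighbors, and the $k^{th}$ nearest neighbor, of every point. It uses $O(n\log^{d+1}n+kn)$ space and processes $O(n^{2+\eps})$ events in total time $O(kn^2+n^{2+\eps})$. It answers a reverse $k$-nearest neighbor query in time $O(\log^dn+k)$.
\end{theorem}
\begin{proof}
The $k$-SYG has $O(kn)$ edges and contains the $k$-NNG~\cite[Lemma 3.2]{RAKW}. It can be maintained with $O(n^2)$ events, in total time $O(kn^2+n\phi(n)\log^{d+1}n)$ and space $O(n\log^{d+1}n)$~\cite[Theorem 5.2]{RAKW}.

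For each point, store the squared lengths of its $k$-SYG edges in the two tournaments of Theorem~\ref{select}. A change to the $k$-SYG causes $O(1)$ updates, and every other exchange is a change to the $k$-NNG. By Theorem~\ref{changes}, there are $O(n^{2+\eps})$ updates in all. The query algorithm of~\cite[Theorem 6.3]{RAKW} needs only the range trees of the $k$-SYG and the $k^{th}$ nearest neighbor of each point, so it applies unchanged.\qed
\end{proof}

\section{Discussion and Conclusion}\label{concl}
We have shown that levels of polynomials of bounded degree have complexity $n^{1+o(1)}$. It follows that the $k$-nearest neighbor graph of moving points changes a near-quadratic number of times, whatever the value of $k$. The proof is by contradiction and gives no explicit bound on the $o(1)$ term. Finding one is a natural next step.

The argument uses the fact that differences of polynomials are again polynomials. It does not cover circles, general algebraic curves, or curves of which we know only that each pair crosses $O(1)$ times. Another open direction is a near-quadratic bound on the number of changes to the Euclidean minimum spanning tree of moving points.

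\end{document}
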